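\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\smallskip\noindent\textsc{Step #1.} \emph{#2}}

\begin{document}

\title{Every Liouville domain is stably Weinstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the product of any $2n$-dimensional Liouville domain with the ball of dimension $2n-2$ is deformation equivalent to a Weinstein domain. This answers a question of Huang and of Breen and Christian. No smaller ball works for all domains.
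\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Liouville domains, the compact convex symplectic manifolds of Eliashberg and Gromov \cite{EG91}, appear in contact topology as fillings, as pages of open books, and as the two halves of a convex hypersurface \cite{Gir91}. If the Liouville vector field is gradient-like for a Morse function, the domain is called \emph{Weinstein}. It then has a handle decomposition and a Stein structure \cite{CE12}. In general it has neither. A Weinstein domain of dimension $2n$ has no homology above degree $n$, while Liouville domains with $H_{2n-1}\neq0$ were found by McDuff \cite{McD91} for $n=2$ and by Massot, Niederkr\"uger and Wendl \cite{MNW13} for all $n$.

\subsection{Stabilization}

The homological obstruction disappears after taking the product with a standard ball $D^{2k}\subset\C^k$ of large enough dimension. Call two Liouville domains \emph{deformation equivalent}, written $V\simeq V'$, if up to diffeomorphism they are joined by a smooth family of Liouville domains. The following was asked by Huang \cite{Hua20} and by Breen and Christian \cite{BC21}.

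\begin{question}
Is every Liouville domain $V$ stably Weinstein? That is, is $V\times D^{2k}$ deformation equivalent to a Weinstein domain for some $k$?
\end{question}

There are two earlier results in this direction. Eliashberg, Ogawa and Yoshiyasu \cite{EOY21}, building on \cite{EG91}, showed that the \emph{completion} of a stabilized domain is symplectomorphic to a Weinstein manifold as soon as its topology permits. Their symplectomorphism is not controlled at infinity, so it gives neither a deformation of the domain nor a Stein filling of its boundary. Breen and Christian \cite{BC21} obtained a deformation, with $k=1$, for the torus bundle domains of \cite{Hua20}, using the explicit dynamics of those examples. We answer the question in general.

\begin{theorem}\label{thm:main}
For every Liouville domain $V$ of dimension $2n$, the product $V\times D^{2n-2}$ is deformation equivalent to a Weinstein domain.
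\end{theorem}

If $H_{2n-1}(V)\ne0$, then $V\times D^{2k}$ is not Weinstein for any $k<n-1$. So the number $n-1$ of stabilizations cannot be lowered in any dimension. We draw two consequences.

\begin{cor}\label{cor:formal}
Let $\lambda_0,\lambda_1$ be Liouville domain structures on $V^{2n}$, $n\geq2$, such that $d\lambda_0$ and $d\lambda_1$ are homotopic through nondegenerate $2$-forms. Then $(V,\lambda_0)\times D^{2n}\simeq(V,\lambda_1)\times D^{2n}$. In particular these two domains have contactomorphic boundaries.
\end{cor}

\begin{cor}\label{cor:lefschetz}
The total space of an exact Lefschetz fibration over the disk whose fiber is any $4$-dimensional Liouville domain is deformation equivalent to a Weinstein domain. In particular its boundary is Stein fillable.
\end{cor}

For $n>2$ we do not determine the least $k$ that works for a given domain. Thus we do not recover the value $k=1$ of \cite{BC21} in those dimensions, and we leave the following open.

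\begin{question}
Suppose $V^{2n}$ has a smooth handle decomposition with indices at most $n+1$. Is $V\times D^2$ deformation equivalent to a Weinstein domain?
\end{question}

\subsection{Convex hypersurfaces and canceling handles}

Honda and Huang \cite{HH18} study a convex hypersurface through its two Liouville halves, and modify it by \emph{bypasses}, which are smoothly canceling pairs of handles. Their trivial bypass amounts to a positive stabilization of an open book: the page gains a handle, another handle cancels it, and the manifold does not change. We use a family of similar cancellations to exchange the unknown dynamics on $V$ for dynamics on a surface. The statements we need about them are proved below.

A suitable map $s\colon V\to\C^m$ defines a convex hypersurface in $V\times S^{2m-1}$. Its positive half $X_s$ has the homotopy type of $V\setminus B$, where $B=s^{-1}(0)$. We choose $s$ so that $X_s$ is Weinstein. Adding one small component to $s$ stabilizes $X_s$ and attaches a family of handles, parametrized by $B$, which cancels the spheres linking $B$. The result is Weinstein if $B$ is, and this is automatic when $B$ is a surface, that is, when $m=n-1$. Finally, the new hypersurface is isotopic through convex hypersurfaces to a product, so its positive half is $V\times D^{2m}$.

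Several ideas are borrowed. The map $s$ comes from the approximately holomorphic theory of Donaldson, Auroux and Mohsen \cite{Don96,Aur97,Moh19}. The passage from such maps to Weinstein structures follows Giroux's treatment \cite{Gir17} of divisor complements in closed manifolds. The space $X_s$ is a symplectic version of Jouanolou's affine bundle over a projective variety \cite{Jou73}. A related decomposition of line bundles along a Donaldson divisor was used by Oba \cite{Oba22}.

\smallskip\noindent
\emph{Organization of the paper.} Section~\ref{sec:prelim} fixes conventions. Section~\ref{sec:convex} constructs the convex hypersurfaces and gives a criterion for their halves to be Weinstein. In Section~\ref{sec:cancel} we attach the canceling handles and identify the result. Section~\ref{sec:existence} produces maps satisfying the criterion. The results stated above are deduced in Section~\ref{sec:applications}.

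\section{Preliminaries on Liouville domains}\label{sec:prelim}

\subsection{Conventions}

On a symplectic manifold, the vector $a^\sharp$ dual to a covector $a$ is defined by $i_{a^\sharp}\omega=a$. A \emph{Liouville domain} is a compact manifold $V$ with a $1$-form $\lambda$ such that $\omega=d\lambda$ is symplectic and $Z=\lambda^\sharp$ points out of $Y=\p V$. The flow of $Z$ gives a collar coordinate $t\le0$ with $\lambda=e^t\beta$, where $\beta$ is a contact form on $Y$. We write $\xi=\ker\beta$, and $R$ for the Reeb field of $\beta$. The completion $\widehat V$ is obtained by allowing $t>0$. The \emph{skeleton} is the set of points whose forward trajectories stay in $V$.

Any compact domain in $\widehat V$ that contains the skeleton in its interior, and out of which $Z$ points transversely, is deformation equivalent to $V$. Corners of products are rounded.

The domain is \emph{Weinstein} if there is a Morse function $\phi$, constant on $Y$, with $d\phi(Z)\ge c(|Z|^2+|d\phi|^2)$. Here and below $c$ and $C$ denote positive constants, which may change from line to line. We need the following standard fact.

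\begin{lemma}\label{lem:surface}
If $(B,\lambda)$ is a Liouville domain of dimension $2$, then $\lambda-dh$ is Weinstein for some function $h$ vanishing near $\p B$.
\end{lemma}

\begin{proof}
Each component of $B$ has nonempty boundary by Stokes' theorem. So $B$ has a Weinstein form $\lambda_1$ inducing the same orientation. By scaling $\lambda_1$ down and then enlarging the domain in its completion, we arrange that $\lambda_1$ and $\lambda$ have the same integral over each boundary circle. After an isotopy they agree near $\p B$. The areas of the components then agree, and by Moser's theorem we may assume $d\lambda_1=d\lambda$. Now $\nu=\lambda-\lambda_1$ is closed and vanishes near $\p B$. By Cartan's formula, the time-one flow of $\nu^\sharp$ pulls $\lambda_1$ back to $\lambda_1+\nu-dh$, with $h$ vanishing near $\p B$.
\end{proof}

\subsection{A Hermitian form}

For a complex covector $\theta$ on a symplectic vector space, set
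\[
q(\theta)=(\re\theta)\big((\im\theta)^\sharp\big).
\]
On $\C$ this is the Jacobian of $\theta$. It is additive over symplectically orthogonal splittings, and it is divided by $a$ when $\omega$ is multiplied by $a$. Given a compatible complex structure, write $\theta=\theta'+\theta''$ for the decomposition into linear and antilinear parts. With norms scaled so that $|dz|=1$ on $\C$, we have
\begin{equation}\label{eq:q}
q(\theta)=|\theta'|^2-|\theta''|^2.
\end{equation}
So $q$ is a Hermitian form. We write $q(\cdot,\cdot)$ for the associated pairing.

\section{Convex hypersurfaces defined by maps to $\C^m$}\label{sec:convex}

\subsection{The construction}

On $\widehat V\times S^{2m-1}$, with $z=x+iy$ the coordinate on the unit sphere, consider the contact form
\[
\alpha=\lambda+\textstyle\sum_j(x_j\,dy_j-y_j\,dx_j).
\]
Its Reeb flow multiplies $z$ by unit scalars, and $d\alpha$ descends to a product symplectic form on $\widehat V\times\CP^{m-1}$. For a smooth map $s\colon\widehat V\to\C^m$, put
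\[
S(v,z)=z\cdot s(v)=\textstyle\sum_jz_js_j(v),\qquad \nabla s=ds-i\lambda s,\qquad DS=dS-i\alpha S.
\]
The form $DS$ annihilates the Reeb field. It is therefore a covector on $\widehat V\times\CP^{m-1}$, defined up to a unit scalar. Its component along $\widehat V$ is $z\cdot\nabla s$. Its component along $\CP^{m-1}$ is the complex linear form $\zeta\mapsto\zeta\cdot s$ on $z^\perp$, where $d\alpha$ is twice the standard form. Hence $q(DS)$ equals
\begin{equation}\label{eq:Q}
Q_s(z):=q(z\cdot\nabla s)+\tfrac12\big(|s|^2|z|^2-|z\cdot s|^2\big).
\end{equation}
We regard $Q_s$ both as a Hermitian form on $\C^m$ depending on $v$ and, taking $|z|=1$, as a function on $\widehat V\times\CP^{m-1}$.

Let $X_s=\{S\neq0\}\subset\widehat V\times\CP^{m-1}$. It is identified with the half $\{S>0\}$ of the set $\Sigma_s=\{\im S=0\}\subset\widehat V\times S^{2m-1}$. It carries the Liouville form $\Lambda=\alpha-d\arg S$ and the function $\phi=-\log|S|$. Since $DS/S=-d\phi-i\Lambda$, we obtain the identity
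\begin{equation}\label{eq:lyapunov}
d\phi(\Lambda^\sharp)=Q_s/|S|^2;
\end{equation}
compare \cite{Gir17}.

\subsection{Cylindrical ends}

Where $\lambda=e^t\beta$, the splitting $\xi\oplus\langle\p_t,R\rangle$ gives, for $|z|=1$,
\begin{equation}\label{eq:collar}
Q_s=e^{-t}\Big(q_\beta(z\cdot ds|_\xi)+\im\big(\overline{\p_tS}\,(RS-ie^tS)\big)\Big)+\tfrac12\big(|s|^2-|S|^2\big).
\end{equation}
Here $q_\beta$ is defined by $d\beta|_\xi$, and $RS$ is the derivative of $S$ along $R$.

We call $s\colon V\to\C^m$ \emph{cylindrical} if $\p_ts=-\kappa s$ near $Y$ for a constant $\kappa>0$. We then extend $s$ to $\widehat V$ by the same equation. Denote restriction to $t=0$ by a subscript $Y$. For $t\ge0$, formula \eqref{eq:collar} becomes
\begin{equation}\label{eq:end}
e^{2\kappa t}Q_s=e^{-t}(Q_s)_Y+(1-e^{-t})\Big(\kappa|S_Y|^2+\tfrac12\big(|s_Y|^2-|S_Y|^2\big)\Big).
\end{equation}
The last bracket is nonnegative. So positivity of $Q_s$ at $t=0$ persists for all $t>0$.

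\begin{definition}
A cylindrical map $s$ is \emph{admissible} if $Q_s>0$ on the subset $\{S=0\}$ of $V\times\CP^{m-1}$.
\end{definition}

\begin{lemma}\label{lem:admissible}
Let $s$ be admissible.
\begin{enumerate}
\item For all small $b>0$, the set $W_s=\{|S|\ge b\}\subset X_s$ with the form $\Lambda$ is a Liouville domain.
\item Its deformation class is independent of $b$. It is also constant along any smooth path of admissible pairs $(a_u\lambda,s_u)$, $u\in[0,1]$, with constants $a_u>0$ and with a common collar and a common $\kappa$.
\item $\Sigma_s$ is a convex hypersurface with positive region $X_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $V$, the function $|S|$ has a positive lower bound on $\{Q_s\le0\}$, by compactness. At a point of the end where $Q_s\le0$, formula \eqref{eq:end} gives $(Q_s)_Y\le0$. This bounds $|S_Y|$ from below, and then \eqref{eq:end} bounds $t$ from above. Thus $Q_s>0$ on all of $\{|S|\le b\}$ for small $b$. The set $W_s$ is compact because $S$ decays on the end, and $\Lambda^\sharp$ points out of it by \eqref{eq:lyapunov}. This proves (1). Along a path one $b$ works for all $u$, which proves (2).

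For (3), replace $S$ by $f(|S|)S/|S|$, where $f$ is nondecreasing, $f(x)=x$ near $0$, and $f$ is constant for $x\ge b$. By \eqref{eq:lyapunov} the new function has $q(DS)\geq0$, with strict inequality on $\{S=0\}$. The contact vector field with Hamiltonian $\re S$ is $\re S$ times the Reeb field, minus $(\re DS)^\sharp$. Along $\Sigma_s$, the derivative of $\im S$ in this direction is $(\re S)^2+q(DS)>0$.
\end{proof}

\subsection{A Weinstein criterion}

\begin{definition}
A cylindrical map $s$ is \emph{positive} if there is a finite set $P\subset X_s$, lying over the interior of $V$, such that $DS=0$ on $P$ and
\[
Q_s\ge c\min\{1,\dist(\cdot,P)\}^2\quad\text{on }V\times\CP^{m-1}.
\]
\end{definition}

\begin{lemma}\label{lem:positive}
If $s$ is positive, then $s$ is admissible and $W_s$ is Weinstein. Moreover $s$ is transverse to $0$, and $B=s^{-1}(0)\subset V$ with the form $\lambda|_B$ is a Liouville domain, possibly empty.
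\end{lemma}

\begin{proof}
Admissibility is clear. By \eqref{eq:lyapunov} and \eqref{eq:end}, $d\phi(\Lambda^\sharp)>0$ on $X_s\setminus P$. Let $d$ be the distance to $P$. Near $P$ we have $d\phi(\Lambda^\sharp)\ge cd^2$, while $|d\phi|+|\Lambda|\le Cd$ because $DS$ vanishes on $P$. This gives the gradient-like inequality. It also gives $|d\phi|\ge cd$, so $\phi$ is Morse.

On $B$ we have $q(z\cdot ds)>0$ for all $z\ne0$. Hence $\re(z\cdot ds)\neq0$, so $ds$ is onto. The covectors $\re(z\cdot ds)$ make up the annihilator of $TB$. Each nonzero one pairs nontrivially with $\im(z\cdot ds)$, which also annihilates $TB$. So $B$ is symplectic. Near $Y$ it is tangent to $\p_t$, which is therefore its Liouville field there.
\end{proof}

\section{A family of canceling handles}\label{sec:cancel}

In this section we prove the following.

\begin{theorem}\label{thm:cancel}
Let $s\colon V\to\C^m$ be positive, with zero set $B$. Suppose $\lambda|_B-dh$ is Weinstein for some $h$ vanishing near $\p B$. Then $V\times D^{2m}$ is deformation equivalent to a Weinstein domain.
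\end{theorem}

\subsection{Attaching the handles}

Let $\rho$ be a Morse function on $B$ for which the Liouville field of $\lambda|_B-dh$ is gradient-like, and let $P_B$ be its critical set. Since $\p_t\rho>0$ near $\p B$, we can modify $\rho$ there so that $\p_t\rho=\kappa$. We do not need $\rho$ to remain constant on $\p B$.

Extend $\rho$ and $h$ to $V$ so that
\[
d\rho=0\ \text{ and }\ dh=\lambda\quad\text{on the symplectic normal bundle }TB^\omega,
\]
and so that $\p_t\rho=\kappa$ and $\p_th=0$ near $Y$. These requirements are compatible. Indeed, near $Y$ the bundle $TB^\omega$ is invariant under translation in $t$, and $\lambda=i_{\p_t}\omega$ vanishes on it. Set
\[
\sigma=e^{-\rho+ih},\qquad \theta=\nabla\sigma/\sigma=-d\rho-i(\lambda-dh).
\]
Choose a cutoff function $\chi\colon V\to[0,1]$ that equals $1$ near $B$, vanishes near the projection of $P$, and is independent of $t$ near $Y$. For $\delta>0$, the map
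\[
\tilde s=(s,\delta\chi\sigma)\colon V\to\C^{m+1}
\]
is cylindrical and nowhere zero.

\begin{prop}\label{prop:handles}
For small $\delta>0$, the map $\tilde s$ is positive.
\end{prop}

\begin{proof}
Write $(z,z_0)$ for a point of $\C^m\times\C$. All constants are independent of $\delta$.

\step{1}{Near $B$.}
Let $U$ be a compact neighborhood of $B$ on which $\chi=1$, $Q_s(z)\ge c|z|^2$, and $|s|$ is comparable to the distance to $B$. Put $w=\delta z_0\sigma$. Expanding \eqref{eq:Q} over $U$ gives
\begin{equation}\label{eq:expand}
Q_{\tilde s}=Q_s(z)+2\re q(z\cdot\nabla s,w\theta)+|w|^2q(\theta)+\tfrac12|z_0\bar s-\delta\bar\sigma z|^2.
\end{equation}
We estimate the last three terms.

Along $B$, the form $z\cdot\nabla s$ annihilates $TB$ and $\theta$ annihilates $TB^\omega$. So their pairing vanishes on $B$. Over $U$, the second term is therefore at most $C\delta|s||z||z_0|$ in absolute value.

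Let $d$ be the distance to $P_B$. Along $B$, the number $q(\theta)$ is the derivative of $\rho$ along the Liouville field of $\lambda|_B-dh$, so it is at least $cd^2$. Also $|\theta|\le Cd$, because $\theta$ vanishes on $P_B$. Comparing a point of $U$ with the nearest point of $B$ changes $q(\theta)$ by at most $C|s|(d+|s|)$. Hence $q(\theta)\ge cd^2-C|s|^2$ on $U$.

The last term of \eqref{eq:expand} is at least $\frac14|z_0|^2|s|^2-C\delta^2|z|^2$. Altogether,
\[
Q_{\tilde s}\ge(c-C\delta)|z|^2+\big(\tfrac14-C\delta\big)|s|^2|z_0|^2+c\,\delta^2d^2|z_0|^2.
\]
For small $\delta$ this is the required quadratic bound over $U$, with exceptional set $P_B\times\{[0:1]\}$. At those points $s=0$ and $\theta=0$. So the function $\tilde S$ associated with $\tilde s$ is nonzero there, and both components of $D\tilde S$ vanish.

\step{2}{Away from $B$.}
On the closure of $V\setminus U$ we have $|s|\ge c$, and for unit vectors $(z,z_0)$,
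\[
Q_{\tilde s}=Q_s(z)+\tfrac12|z_0|^2|s|^2+O(\delta).
\]
Over the support of $\chi$ the form $Q_s$ is positive definite, so $Q_{\tilde s}>0$ there for small $\delta$. Off that support the error term is zero. There the quadratic bound holds with exceptional set $\{(v,[z:0]):(v,[z])\in P\}$, on which $\tilde S\ne0$ and $D\tilde S=0$.
\end{proof}

\begin{remark}
Near $B$, the minimum of $-\log|\tilde S|$ on a fiber is $-\frac12\log(|s|^2+\delta^2e^{-2\rho})$. So a critical point of $\rho|_B$ of index $j$ contributes a handle of index $2m+j$. When $n=m=1$, each zero of $s$ punctures the surface $V$, which adds a $1$-handle, and the new $2$-handle cancels it. This is a positive stabilization, the operation underlying the trivial bypass of \cite{HH18}.
\end{remark}

\subsection{Triviality of the construction}

\begin{prop}\label{prop:trivial}
$W_{\tilde s}\simeq V\times D^{2m}$.
\end{prop}

\begin{proof}
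Let $f\colon V\to\C^{m+1}$ be cylindrical and nowhere zero, and replace $\lambda$ by $a\lambda$. For a unit vector $z\in\C^{m+1}$ with $z\cdot f=0$, formula \eqref{eq:Q} reads
\[
Q_f=a^{-1}q(z\cdot df)+\tfrac12|f|^2,
\]
where $q$ still refers to $d\lambda$. This has two consequences. If $f$ is admissible for $a=1$, it is admissible for all $a\ge1$. And for $a$ large, all members of any given compact smooth family of such maps are admissible.

Join $\tilde s$ to $(0,e^{-\rho})$ as follows. First deform $h$ linearly to $0$, so that the last component becomes real and nonnegative. Then interpolate linearly to $(0,e^{-\rho})$. All of these maps are cylindrical and nowhere zero. So by first increasing $a$ and then following this homotopy, we obtain a path of admissible pairs from $(\lambda,\tilde s)$ to $(a\lambda,(0,e^{-\rho}))$.

For the last pair, the half $\{S>0\}$ is the product of $\widehat V$ with the open unit ball of $\C^m$, with the form $a\lambda+\sum(x_jdy_j-y_jdx_j)$. For small $b$, the domain $\{|S|\ge b\}$ contains the skeleton of $\widehat V\times\C^m$ in its interior. It is therefore deformation equivalent to $V\times D^{2m}$. Lemma~\ref{lem:admissible}(2) completes the proof.
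\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cancel}]
The domain $W_{\tilde s}$ is Weinstein by Proposition~\ref{prop:handles} and Lemma~\ref{lem:positive}. Now apply Proposition~\ref{prop:trivial}.
\end{proof}

\section{Existence of positive maps}\label{sec:existence}

\subsection{Approximately holomorphic maps}

Put $r=e^t$ near $Y$. Fix a compatible almost complex structure $J$ on $\widehat V$ that, near $Y$, preserves $\xi$ and sends $\p_t$ to $R$. For a real function $u$ write $d^cu=-du\circ J$. Then $du+i\,d^cu=2\p u$, and $d^cr=\lambda$ near $Y$.

Let $K$ be a large integer and $\epsilon=K^{-1/2}$. In this section norms and distances on $V$ refer to the metric $K\omega(\cdot,J\cdot)$. We write $\nabla s=ds-iK\lambda s=\p s+\dbar s$. \emph{Uniform} means independent of $K$, and all constants in Steps 1--4 below are uniform. A section is \emph{$\eta$-transverse} if, wherever its norm is at most $\eta$, its covariant derivative has a right inverse of norm at most $1/\eta$.

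\begin{theorem}[Donaldson, Auroux, Mohsen]\label{thm:DAM}
For each $m\geq1$ there are $C,\eta>0$ such that, for all large $K$, there is a map $s$ from a neighborhood of $V$ to $\C^m$ with the following properties.
\begin{enumerate}
\item $|\nabla^js|\le C$ for $0\le j\le3$, and $|\dbar s|+|\nabla\dbar s|\le C\epsilon$.
\item $s$ is $\eta$-transverse on $V$, and $s|_Y$ is $\eta$-transverse on $Y$.
\end{enumerate}
\end{theorem}

Uniform transversality along a given compact real submanifold is the main theorem of \cite{Moh19}; see also \cite{IMP00}. By \cite[Theorem 2]{Aur97}, which extends \cite{Don96}, a further perturbation of any prescribed small $C^1$-size achieves uniform transversality on $V$. If it is small enough, it preserves transversality on $Y$. These results are usually stated on closed manifolds. Their proofs add peak sections, with bounded coefficients and centered on a net, and apply unchanged over a compact subset of $\widehat V$. Such sums satisfy (1).

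\subsection{From transversality to positivity}

\begin{theorem}\label{thm:existence}
For every $m\ge1$, every Liouville domain is deformation equivalent to one that admits a positive map to $\C^m$.
\end{theorem}

\begin{proof}
Take $s$ from Theorem~\ref{thm:DAM}, with $K$ as large as the argument requires. Throughout, $z$ is a unit vector and $S=z\cdot s$.

\step{1}{Transversality along the contact planes.}
At a point of $Y$, multiply $z$ by a unit scalar so that $\re(z\cdot\p s)$ vanishes on $R$. This real covector then has the same norm on $\xi$ as on $TY$. Where $|s|\le\eta$, the latter norm is at least $\eta-C\epsilon$. By the derivative bounds, a similar estimate holds on a collar $N=\{r\ge1-\ell\epsilon\}$ for some uniform $\ell>0$. After decreasing $\eta$ we therefore have:
\begin{equation}\label{eq:T}
\text{if }|s|\le\eta,\text{ then }|z\cdot\p s|\ge\eta,\text{ and on $N$ also }\big|(z\cdot\p s)|_\xi\big|\ge\eta.
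\end{equation}

\step{2}{Changing the Liouville form.}
Let $A$ be a large constant. It depends only on the constants chosen so far, and is subject to one condition here and one in Step 5. Fix a smooth convex function $\psi_1$ that vanishes on $(-\infty,-\ell]$ and has slope $A$ on $[-\ell/2,\infty)$. Set $\psi=\psi_1((r-1)/\epsilon)$, extended by zero. Its derivatives are uniformly bounded, and $d^c\psi=K\epsilon\psi_1'\lambda$. The form $dd^c\psi$ is $J$-invariant and nonnegative. We take $A$ so large that $|d(\psi-\log|s|)|\ge2$ wherever $|s|\ge\eta$ and $r\ge1-\ell\epsilon/2$.

We claim that for every small $\delta_0>0$ there is a real function $g$, vanishing near $Y$ and with $\|g\|_{C^3}\le\delta_0$, such that the differential of
\[
H=\psi+g-\log|s|
\]
is uniformly transverse on $\{|s|\ge\eta\}$.

To see this, consider first a $C^3$-bounded set of functions on a closed ball. Given $\delta>0$, there is $\gamma>0$ such that each member has $\gamma$-transverse differential after adding some linear function of norm at most $\delta$. This follows from Sard's theorem, since the set has compact closure in $C^2$.

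Now cover $\{|s|\ge\eta\}\setminus\{r>1-\ell\epsilon/2\}$ by balls of a small uniform radius, centered on a net. Choose the radius so that the doubled balls avoid $Y$ and lie in $\{|s|\ge\eta/2\}$. Divide the balls into a uniform number of classes, so that the doubled balls in each class are disjoint. Treat one class at a time, adding linear functions cut off in the doubled balls. At each stage choose $\delta$ much smaller than the transversality constants already obtained. The number of stages is uniform, so the claim follows.

Put
\[
u=\psi+g,\qquad \mu=K\lambda+d^cu,\qquad s_1=e^{-u}s.
\]
The form $K\omega+dd^c\psi$ is compatible with $J$ and uniformly comparable to $K\omega$, while $dd^cg=O(\delta_0)$. Fix $\delta_0$ small. Then the segment from $K\lambda$ to $\mu$ consists of Liouville domain structures. Moreover, by \eqref{eq:q}, the Hermitian form $q_\mu$ that $\mu$ defines on $V\times\CP^{m-1}$ satisfies
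\begin{equation}\label{eq:qmu}
q_\mu(\theta)\ge c|\theta'|^2-C|\theta''|^2.
\end{equation}

Form $DS_1$ from the pair $(\mu,s_1)$ and let $\Theta=e^uDS_1$. Then $Q_{s_1}=e^{-2u}q_\mu(\Theta)$. The component of $\Theta$ along $V$ is $z\cdot\nabla s-2S\,\p u$, and its component along $\CP^{m-1}$ is $\zeta\mapsto\zeta\cdot s$. In particular $\Theta''=z\cdot\dbar s$, which is $O(\epsilon)$ in $C^1$.

\step{3}{The zeros of $\Theta'$.}
Where $|s|\le\eta$, we have $|\Theta'|\ge\eta/2$. This follows from \eqref{eq:T}, because $\p g$ is small and $\p\psi$ vanishes outside $N$ and on $\xi$.

Suppose then that $|\Theta'|$ is less than a small uniform constant at some point. There $|s|>\eta$. The component along $\CP^{m-1}$ shows that $[z]$ is close to $[\bar s]$, so $|S|\ge\eta/2$. In unitary affine coordinates $\zeta$ on the fibers, centered at $[\bar s]$, the function $\phi=-\log|S_1|$ is
\[
\phi=H(v)+\tfrac12\log(1+|\zeta|^2).
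\]
Hence $d\phi$ is uniformly transverse near this point. Since $\re(\Theta/S)=-d\phi$, we have
\[
\Theta'/S=-2\p\phi-\overline{\Theta''/S}.
\]
So $\Theta'/S$ is uniformly transverse as well, and it is uniformly bounded in $C^2$. It is a section of a bundle whose real rank equals the dimension of the base. By the inverse function theorem, the zero set $P$ of $\Theta'$ is finite and uniformly separated, and
\begin{equation}\label{eq:lower}
|\Theta'|\ge c\min\{1,\dist(\cdot,P)\}.
\end{equation}
The set $P$ lies on the graph of $[\bar s]$ over $\{|s|>\eta\}$, so its projection to $V$ is uniformly separated too. By the choice of $A$, it stays a uniform distance from $Y$.

\step{4}{Making $\Theta''$ vanish on $P$.}
We use the correction of \cite{Gir17}. Let $p$ be the projection of a point of $P$. Near $p$, choose a unitary gauge in which the connection form of $\nabla$ is uniformly bounded in $C^2$. In this gauge, subtract from $s$ the antilinear function that vanishes at $p$ and has derivative $\dbar s(p)$, cut off in a ball of small uniform radius. Do this for every $p$, in disjoint balls, and leave $u$ unchanged.

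The change in $s$ is $O(\epsilon)$ in $C^2$. It preserves $s(p)$ and $\p s(p)$, and it makes $\dbar s(p)=0$. So both the change in $\Theta'$ and the new $\Theta''$ are at most $C\epsilon\min\{1,\dist(\cdot,P)\}$. By \eqref{eq:qmu} and \eqref{eq:lower}, for large $K$ the new map $s_1$ has $DS_1=0$ on $P$ and satisfies the quadratic bound in the definition of positivity. It remains to make it cylindrical.

\step{5}{The cylindrical end.}
Near $Y$ we have $\mu=K(1+\epsilon A)\lambda$. From now on let $\beta=\mu|_Y$ and let $R$ be its Reeb field. By \eqref{eq:collar}, once $s_1|_Y$ is fixed, the value of $Q_{s_1}$ along $Y$ is an affine function of the normal derivative $\p_ts_1$. It is positive for the actual normal derivative, by Step 4. We claim that it is also positive for the normal derivative $-\kappa s_1$, where
\[
\kappa=\frac{1+\epsilon A}{2\epsilon A}.
\]

Since $u$ is constant on $Y$, we may compute with $s$ in place of $s_1$. Assume $\epsilon A\le1$. In this paragraph the constants are independent of both $K$ and $A$. The vector $R$ has length $O(\epsilon)$, so $\nabla_Rs=O(\epsilon)$. That is,
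\[
RS=\frac{iS}{1+\epsilon A}+O(\epsilon).
\]
As $\kappa\epsilon\le1/A$, it follows that
\[
-\kappa\im\big(\bar S(RS-iS)\big)=\tfrac12|S|^2+O(1/A).
\]
By \eqref{eq:q} and \eqref{eq:T}, the right-hand side of \eqref{eq:collar} is thus
\[
q_\beta(z\cdot ds|_\xi)+\tfrac12|s|^2+O(1/A)\ \ge\ \tfrac12\eta^2-C/A-C\epsilon^2.
\]
Our second condition on $A$ is $C/A<\eta^2/4$. The claim then holds for large $K$.

Now fix $K$ and extend $s_1$ smoothly past $Y$. For small $\tau>0$, choose a cutoff function $\chi(t)\in[0,1]$ that vanishes for $t\le0$, equals $1$ for $t\ge\tau$, and satisfies $|t\chi'|\le\tau$. Set
\[
s_2=(1-\chi)s_1+\chi\,e^{-\kappa t}s_1|_Y.
\]
The two maps being interpolated agree on $Y$. So for $0\le t\le2\tau$, the $1$-jet of $s_2$ is within $O(\tau)$ of a convex combination of their $1$-jets on $Y$. By the claim, $Q_{s_2}>0$ there when $\tau$ is small. Hence $s_2$ is a positive map on the domain $V\cup(Y\times[0,2\tau])$ with the form $\mu$. This domain is deformation equivalent to $(V,\lambda)$.
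\end{proof}

\section{Applications to stabilized domains}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n=1$ this is Lemma~\ref{lem:surface}. For $n\ge2$, Theorem~\ref{thm:existence} allows us to assume that $V$ has a positive map to $\C^{n-1}$. Its zero set is a Liouville domain of dimension $2$, by Lemma~\ref{lem:positive}. By Lemma~\ref{lem:surface}, Theorem~\ref{thm:cancel} applies with $m=n-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:formal}]
By Theorem~\ref{thm:main}, each $(V,\lambda_i)\times D^{2n}$ can be deformed to the product of a Weinstein domain with $D^2$. Such a product is subcritical, that is, all its handles have index less than half the dimension. The two resulting symplectic forms on $V\times D^{2n}$ are homotopic through nondegenerate $2$-forms. In dimension greater than $4$, subcritical Weinstein structures with this property are Weinstein homotopic \cite[Chapter 14]{CE12}. The statement about boundaries follows from Gray's theorem.
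\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lefschetz}]
If the fiber is $V$, then up to deformation the total space is $V\times D^2$ with Weinstein $3$-handles attached along Legendrian lifts of the vanishing cycles. Deform $V\times D^2$ to a Weinstein domain by Theorem~\ref{thm:main}, and carry the attaching spheres along by Gray's theorem. The result is Weinstein. Finally, every Weinstein domain can be deformed to a Stein domain \cite[Chapter 13]{CE12}.
\end{proof}

\end{document}
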